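\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SA}{\mathcal{A}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Prob}{\operatorname{Prob}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Almost contact manifolds are Liouville fillable]{Almost contact manifolds of dimension at least five are Liouville fillable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every homotopy class of almost contact structures on a closed manifold of dimension at least $5$ is shown to contain a Liouville fillable contact structure, and in particular a tight one.
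\end{abstract}

\maketitle

\section{Introduction}

An almost contact structure on a manifold $M^{2n-1}$ is a cooriented hyperplane field together with a complex structure on it. A contact structure $\xi=\ker\alpha$ determines one up to homotopy, by means of the symplectic form $d\alpha|_\xi$. On a closed manifold every homotopy class arises in this way. This is due to Lutz and Martinet in dimension $3$, to Casals, Pancholi and Presas \cite{CPP} in dimension $5$ (see also Etnyre \cite{Et}), and to Borman, Eliashberg and Murphy \cite{BEM} in general.\\

\noindent These theorems do not produce boundaries of symplectic manifolds. The structures of \cite{CPP} contain a plastikstufe and those of \cite{BEM} are overtwisted, whereas the boundary of a Liouville domain contains no plastikstufe and is tight, i.e.\ not overtwisted \cite{Ni,BEM}. One is led to ask which homotopy classes contain a tight structure and, more ambitiously, a fillable one. In dimension $3$ there are manifolds with no tight structure at all \cite{EH}.\\

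\noindent In higher dimensions the main source of examples is Eliashberg's construction of Stein manifolds \cite{El}. Geiges applied it to highly connected manifolds \cite{Ge1,Ge2}, and Bowden, Crowley and Stipsicz \cite{BCS} showed that a homotopy class contains a Stein fillable structure exactly when a certain bordism class vanishes. Beyond this case tight structures have been found on special families, such as the manifolds of Massot, Niederkr\"uger and Wendl \cite{MNW} and products with a $2$--torus \cite{BGM,AZ}. The articles \cite{BGMZ,Zh} construct tight non--fillable structures in a homotopy class under the hypothesis that it already contains a tight one. Closest to our method is the work of Ajij, Chakraborty and Sen \cite{ACS}, which follows Fine and Panov \cite{FP}. They use approximately holomorphic submanifolds to show that a closed connected oriented manifold of odd dimension receives a map of non--zero degree from some Liouville fillable contact manifold.\\

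\noindent We shall find a Liouville fillable structure on the given manifold and in the given homotopy class. Three ingredients enter the argument:
\begin{itemize}
\item[-] The $h$--principle of Eliashberg and Murphy \cite{EM} for Liouville cobordisms with an overtwisted concave end.
\item[-] Donaldson's symplectic submanifolds \cite{Do,Au}, in the presence of a contact boundary \cite{IMP,Pr,Mo}, and the construction of open books by Giroux and Mohsen \cite{Gi}.
\item[-] Surgery below the middle dimension as a source of Weinstein cobordisms, as in \cite{Ge2,BCS}.
\end{itemize}
The observation that joins them is the following. The concave end of an Eliashberg--Murphy cobordism cannot be filled, but the concave end of a Donaldson submanifold of it can. The outcome is our main result.

\begin{theorem}\label{main}
Let $M$ be a closed oriented manifold of dimension $2n-1\geq5$, not necessarily connected. Every homotopy class of almost contact structures on $M$ contains a contact structure $\xi$ such that $(M,\xi)$ is the boundary of a connected Liouville domain.
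\end{theorem}

\begin{corollary}\label{cor:tight}
On a closed manifold of dimension at least $5$, every almost contact structure is homotopic to a tight contact structure.
\end{corollary}

\noindent To our knowledge the Corollary was itself open, already in dimension $5$.

\begin{remark}
Theorem \ref{main} fails in dimension $3$ by \cite{EH}. It also fails in every dimension $2n-1\geq5$ if Liouville is replaced by Stein. Indeed, the inclusion of the boundary in such a Stein domain is an isomorphism on $\pi_1$. If the boundary were aspherical, for instance a torus, the domain would retract onto it, which is impossible. Simply connected counterexamples are given in \cite{BCS}.
\end{remark}

\noindent On the way we show that contact submanifolds of the kind constructed in \cite{IMP} can be taken to be fillable, even in an overtwisted manifold.

\begin{theorem}\label{thm:sub}
Let $(Y,\xi)$ be a closed contact manifold of dimension $2m-1\geq5$ and $E\to Y$ a complex vector bundle of rank $r$, with $1\leq r\leq m-1$. Then $E$ has a section, transverse to zero, whose zero set is a Liouville fillable contact submanifold.
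\end{theorem}

\noindent The argument is distributed in the following manner:
\begin{itemize}
\item[-] Section \ref{sec:prelim} states the flexibility results that we use. They provide a Liouville cobordism from a contact sphere to any contact manifold of dimension at least $5$.
\item[-] Section \ref{sec:trans} constructs approximately holomorphic sections over a Liouville cobordism. We need three transversality conditions at once, and we include a complete proof based on the Lov\'asz local lemma.
\item[-] Section \ref{sec:concave} shows that the zero set is a Liouville cobordism and fills its concave end with a page of an open book. Theorem \ref{thm:sub} follows.
\item[-] Section \ref{sec:surgery} transfers a filling along a normal cobordism.
\item[-] Section \ref{sec:end} applies all this to $Y=M\times X$ and $E=TX$, where $X$ is a complex surface of Euler characteristic $1$. The zero set is then normally cobordant to $M$, and Theorem \ref{main} is obtained.
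\end{itemize}

\section{Preliminaries.}\label{sec:prelim}

\subsection{Almost contact structures}
All contact structures are cooriented. Since $SO(2n-1)/U(n-1)=SO(2n)/U(n)$, we regard an almost contact structure on $M^{2n-1}$ as a complex structure $\zeta$ on the oriented bundle $\R\oplus TM$. A symplectic form on a vector bundle determines a homotopy class of complex structures, namely that of the ones it tames. The class of a contact structure $\ker\alpha$ is the one determined by $dt\wedge\alpha+d\alpha$.\\

\noindent For a cobordism $W$ from $\partial_-W$ to $\partial_+W$ we identify $TW|_{\partial_\pm W}$ with $\R\oplus T\partial_\pm W$, using a vector field which enters through $\partial_-W$ and exits through $\partial_+W$. If $Q$ is a compact connected manifold, $Q^\circ$ denotes the complement of an open ball in its interior. The new boundary sphere is always counted as part of the negative boundary.

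\begin{lemma}\label{lem:destab}
Let $Q^{2m}$ be a compact connected manifold with a stable complex structure. Suppose that over $\partial Q$ this structure is homotopic to the stabilization of a complex structure $\zeta$ on $TQ|_{\partial Q}$. Then $\zeta$ extends to an almost complex structure on $Q^\circ$ whose stabilization is homotopic to the given one.
\end{lemma}

\begin{proof}
The fibrations $SO(2j)/U(j)\to SO(2j+2)/U(j+1)\to S^{2j}$ show that the pair $(SO/U,\,SO(2m)/U(m))$ is $(2m-1)$--connected. Up to homotopy $Q^\circ$ is obtained from $\partial Q$ by attaching cells of dimension at most $2m-1$. Hence there are no obstructions.
\end{proof}

\subsection{Liouville cobordisms}
A Liouville cobordism is a compact cobordism $W$ with a $1$--form $\lambda$ such that $d\lambda$ is symplectic and the vector field $Z$ defined by $\iota_Zd\lambda=\lambda$ enters transversely through the concave end $\partial_-W$ and exits transversely through the convex end $\partial_+W$. Then $\lambda$ restricts to a contact form on both ends. If $\partial_-W=\emptyset$ we call $W$ a Liouville domain, or a Liouville filling of $\partial_+W$. Two Liouville cobordisms can be stacked along contactomorphic ends, after rescaling one form and inserting a piece of the symplectization.\\

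\noindent We use the following four results.

\begin{theorem}[\cite{BEM}]\label{thm:bem}
Every almost contact structure on a closed manifold of dimension at least $3$ is homotopic to an overtwisted contact structure.
\end{theorem}

\begin{theorem}[Theorem 1.1 in \cite{EM}]\label{thm:em}
Let $W$ be a compact connected almost complex cobordism of dimension $2m\geq6$ with both ends non--empty. Let $\xi_\pm$ be contact structures on $\partial_\pm W$ in the induced homotopy classes, with $\xi_-$ overtwisted. Then $W$ has the structure of a Liouville cobordism inducing $\xi_-$ and $\xi_+$.
\end{theorem}

\begin{theorem}[\cite{El}, Theorem 13.1 in \cite{CE}]\label{thm:el}
Let $W$ be a compact almost complex cobordism of dimension $2n\geq6$, built on $\partial_-W$ with handles of index at most $n$. Let $\xi_-$ be any contact structure on $\partial_-W$ in the induced homotopy class. Then $W$ has the structure of a Liouville (in fact Weinstein) cobordism inducing $\xi_-$, whose symplectic form determines the given homotopy class of almost complex structures.
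\end{theorem}

\begin{theorem}[\cite{BCS}]\label{thm:bcs}
Let $\zeta$ be an almost contact structure on $S^{2n-1}$, $n\geq3$, whose stabilization extends over the ball. Then $\zeta$ is homotopic to a Stein fillable contact structure.
\end{theorem}

\noindent The last statement is a special case of \cite[Theorem 1.2]{BCS}. The criterion for Stein fillability given there depends only on the stable complex structure, and $\zeta$ is stably homotopic to the standard structure.

\begin{corollary}\label{cor:em}
Let $Q$ be a compact connected stably complex manifold of dimension $2m\geq6$ with non--empty boundary. Let $\xi$ be a contact structure on $\partial Q$ in the induced stable class. Then $Q^\circ$ is a Liouville cobordism from a contact sphere to $(\partial Q,\xi)$.
\end{corollary}

\begin{proof}
Extend the almost contact structure of $\xi$ over $Q^\circ$ by Lemma \ref{lem:destab}. Apply Theorem \ref{thm:bem} to the sphere, and then Theorem \ref{thm:em}.
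\end{proof}

\section{Approximately holomorphic sections.}\label{sec:trans}

In this section and the next one $(W^{2m},\lambda)$ is a Liouville cobordism and $\omega=d\lambda$. We fix a complex vector bundle $E\to W$ of rank $r$, $1\leq r\leq m-1$, trivialized near $\partial_-W$. On $\partial W$ we write $\alpha$ for the restriction of $\lambda$, $\xi$ for its kernel and $R$ for its Reeb field.\\

\noindent Choose an $\omega$--compatible almost complex structure $J$ with $J\xi=\xi$ and $JZ=R$ along $\partial W$. Then $Z$ is orthogonal to $\partial W$ for the metric $g=\omega(\cdot,J\cdot)$. Choose also a Hermitian metric and a unitary connection $\nabla^E$ on $E$, both standard in the trivialization near $\partial_-W$. All these data are extended a little beyond $\partial W$. For a large parameter $k$ set
$$\nabla=\nabla^E-ik\lambda,\qquad g_k=kg,$$
and split $\nabla s=\partial s+\bar\partial s$ into its complex linear and antilinear parts. Because $\omega$ is exact, $\nabla$ is a connection on the same bundle $E$ for every $k$. This will give us control on the topology of the zero set.\\

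\noindent Norms and the distance $d$ refer to $g_k$ unless otherwise stated. The letter $C$ denotes positive constants depending only on the data chosen above, and not on $k$. For a linear map $A$ between Hermitian spaces let $\mu(A)=\min_{|u|=1}|A^*u|$. The function $\mu$ is $1$--Lipschitz, and $\mu(A)>0$ if and only if $A$ is onto. Near $\partial_-W$ we write a section as $s=(s',f)\in\C^{r-1}\oplus\C$. Define
\begin{align*}
T_1(s,x)&=|s(x)|+\mu(\partial s(x)), && x\in W_1:=W,\\
T_2(s,x)&=|s(x)|+\mu(\partial s(x)|_\xi), && x\in W_2:=\partial W,\\
T_3(s,x)&=|s'(x)|+\mu(\partial s'(x)|_\xi), && x\in W_3:=\partial_-W.
\end{align*}
The function $T_3$ is omitted if $r=1$.

\begin{theorem}\label{thm:trans}
There are constants $C,\eta>0$ such that for every large $k$ the bundle $E$ has a section $s$ with
\begin{equation}\label{eq:ah}
|s|+|\nabla s|+|\nabla\nabla s|\leq C,\qquad|\bar\partial s|\leq Ck^{-1/2},
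\end{equation}
and $T_i(s,x)\geq\eta$ for all $i$ and all $x\in W_i$.
\end{theorem}

\noindent Statements of this kind go back to \cite{Do,Au}, and to \cite{IMP,Pr,Mo} for the conditions along $\xi$. We keep Donaldson's peak sections. His quantitative Sard theorem and globalization process are replaced by a probabilistic argument.

\subsection{Two local lemmas}
Let $\SA$ be the space of complex affine maps $\C^m\to\C^r$, with a fixed Hermitian norm.

\begin{lemma}\label{lem:peak}
For large $k$, $p\in W$ and $a\in\SA$ there is a section $\sigma_{p,a}$ of $E$, linear in $a$, such that:
\begin{itemize}
\item[a.] At any point $x$, the norms of $\sigma_{p,a}$, $\nabla\sigma_{p,a}$, $\nabla\nabla\sigma_{p,a}$ and $k^{1/2}\bar\partial\sigma_{p,a}$ are at most $C|a|e^{-d(p,x)}$.
\item[b.] If $d(p,x)\leq1$, the map $a\mapsto(\sigma_{p,a}(x),\partial\sigma_{p,a}(x))$ is an isomorphism from $\SA$ to $E_x\oplus\Hom_\C(T_xW,E_x)$ whose inverse has norm at most $C$.
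\end{itemize}
\end{lemma}

\begin{proof}
Take Darboux coordinates $z\in\C^m$ centered at $p$ in which $J(p)$ is the standard structure $J_0$, and a unitary frame of $E$ over the chart. By compactness, the chart can be taken to be a ball of radius independent of $p$, and the chart and the frame to have uniformly bounded derivatives. Write $\lambda=\lambda_0+dh$, where $\lambda_0=\frac i4\sum(z_jd\bar z_j-\bar z_jdz_j)$. Let $\chi$ be a fixed cut--off function supported in the ball and equal to $1$ near its center. Put $w=k^{1/2}z$ and
$$\sigma_{p,a}=\chi(z)\,e^{ikh}\,e^{-|w|^2/4}\,a(w).$$
In the coordinates $w$, and in the frame multiplied by $e^{ikh}$, we have
$$\nabla=d+\tfrac14\sum(w_jd\bar w_j-\bar w_jdw_j)+O(k^{-1/2}),\qquad J=J_0+O(k^{-1/2}|w|).$$
The derivatives of $\chi$ and the Christoffel symbols are $O(k^{-1/2})$. If the error terms are dropped, the covariant derivative of $e^{-|w|^2/4}a(w)$ is
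$$e^{-|w|^2/4}\Big(da-\tfrac12\,a(w)\sum\bar w_jdw_j\Big),$$
which is $J_0$--linear. Thus each of the four norms in a.\ is bounded by $|a|e^{-|w|^2/4}$ times a fixed polynomial in $|w|$. Since $d(p,x)\leq C|w|$ on the chart, a.\ follows. If $d(p,x)\leq1$, then $|w|\leq2$ and $\chi=1$ near $x$. The map in b.\ then differs by $O(k^{-1/2})$ from a map which is triangular in $(a(w),da)$ with diagonal entries $e^{-|w|^2/4}$.
\end{proof}

\begin{lemma}\label{lem:vol}
Fix integers $q,l\geq1$ and $K\geq1$. For $0<\ve<1$ the set
$$\{(y,A)\in\C^l\oplus\Hom_\C(\C^q,\C^l):\ |A|\leq K,\ |y|+\mu(A)\leq\ve\}$$
has volume at most $c(q,l,K)\,\ve^{2q+2}$.
\end{lemma}

\begin{proof}
Choose $O(\ve^{2-2l})$ unit vectors $u_j\in\C^l$ such that every unit vector is within $\ve$ of $e^{i\theta}u_j$ for some $j$ and $\theta$. This is possible because $\CP^{l-1}$ has dimension $2l-2$. A point of the set satisfies $|y|\leq\ve$ and $|A^*u_j|\leq(K+1)\ve$ for some $j$. For each $j$, these conditions and $|A|\leq K$ define a set of volume $O(\ve^{2l}\ve^{2q})$.
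\end{proof}

\subsection{Proof of Theorem \ref{thm:trans}}
We use the Lov\'asz local lemma in the following form \cite[Corollary 5.1.2]{AS}. Consider finitely many events, each of probability at most $\beta$ and each mutually independent of all the others except at most $\Delta$ of them. If $e\beta(\Delta+1)\leq1$, then with positive probability none of them occurs.\\

\noindent{\it The random section}: Let $\Lambda$ be a maximal $1$--separated subset of $W$. The closed unit balls $B_p$ centered at $p\in\Lambda$ cover $W$. By comparison of volumes, a ball of radius $t\geq1$ contains at most $Ct^{2m}$ points of $\Lambda$. Therefore
\begin{equation}\label{eq:tail}
\sum_{p\in\Lambda,\ d(p,x)\geq t}e^{-d(p,x)}\leq Ce^{-t/2}\qquad\mbox{for all }x\mbox{ and all }t\geq0.
\end{equation}
Let $(a_p)_{p\in\Lambda}$ be independent and uniformly distributed in the unit ball of $\SA$. Fix a small $\ve>0$, to be determined, and put $D=4\log(1/\ve)$. The constants $C$ below do not depend on $\ve$. Define
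$$s=\sum_{p\in\Lambda}\sigma_{p,a_p},\qquad s_p=\sum_{p'\in\Lambda,\ d(p,p')\leq D}\sigma_{p',a_{p'}}.$$
By Lemma \ref{lem:peak}.a and (\ref{eq:tail}), the sections $s$ and $s_p$ satisfy (\ref{eq:ah}) for every value of the coefficients, and
\begin{equation}\label{eq:trunc}
|T_i(s,x)-T_i(s_p,x)|\leq Ce^{-D/2}=C\ve^2\qquad\mbox{for }x\in W_i\cap B_p.
\end{equation}
Let $\SE_p$ be the event that $T_i(s_p,x)<\ve$ for some $i$ and some $x\in W_i\cap B_p$.\\

\noindent{\it The probability of $\SE_p$}: Fix $x\in W_i\cap B_p$ and condition on all the coefficients except $a_p$. By Lemma \ref{lem:peak}.b and (\ref{eq:ah}), the pair $(s_p(x),\partial s_p(x))$ has a density bounded by $C$ and supported in a ball of radius $C$. The same is true of its orthogonal projections obtained by restricting the derivative to $\xi$ and by forgetting the last component. Put $q_1=m$ and $q_2=q_3=m-1$. Lemma \ref{lem:vol} gives
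$$\Prob\big(T_i(s_p,x)\leq t\big)\leq Ct^{2q_i+2}\qquad\mbox{for }0<t<1.$$
The function $T_i(s_p,\cdot)$ is $C$--Lipschitz on $W_i\cap B_p$, by (\ref{eq:ah}) and because $J$ and $\xi$ have bounded derivatives. For large $k$ the ball $B_p$ is almost Euclidean and $\partial W$ is almost flat in it. Hence a maximal $\ve$--separated subset of $W_i\cap B_p$ has at most $C\ve^{-\dim W_i}$ points. If $\SE_p$ occurs, then $T_i(s_p,\cdot)\leq C\ve$ at one of these points, for some $i$. Since $\dim W_i\leq2q_i+1$ in the three cases,
$$\Prob(\SE_p)\leq C\sum_i\ve^{2q_i+2-\dim W_i}\leq C\ve.$$

\noindent{\it Conclusion}: The event $\SE_p$ depends only on the coefficients $a_{p'}$ with $d(p,p')\leq D$. It is thus mutually independent of the events $\SE_{p''}$ with $d(p,p'')>2D$, and we may take $\Delta=CD^{2m}$. The hypothesis of the local lemma follows from an inequality of the form
$$C\ve\,(\log(1/\ve))^{2m}\leq1.$$
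Choose $\ve$, independently of $k$, so small that this holds and that the error in (\ref{eq:trunc}) is at most $\ve/2$. Then for some choice of the coefficients no $\SE_p$ occurs. The corresponding section $s$ satisfies the statement with $\eta=\ve/2$.\hfill$\Box$

\section{The zero set and its concave end.}\label{sec:concave}

The purpose of this section is the following statement. Nothing is assumed about the contact structure on $\partial_-W$.

\begin{theorem}\label{thm:zero}
Let $s$ be the section of Theorem \ref{thm:trans}, with $k$ large enough. Then $s$ and $s|_{\partial W}$ are transverse to zero, and $V=s^{-1}(0)$ has the following properties:
\begin{itemize}
\item[a.] $(V,\lambda|_V)$ is a Liouville cobordism with ends $\partial_\pm V=V\cap\partial_\pm W$.
\item[b.] The derivative of $s$ identifies the symplectic normal bundle $(TV)^\omega$ with $E$, and carries $\omega$ to a form which tames the complex structure of $E$.
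\item[c.] The contact manifold $\partial_-V$ has a Liouville filling $P$.
\end{itemize}
In particular $P\cup V$ is a Liouville filling of $\partial_+V$.
\end{theorem}

\noindent We shall use one compactness remark several times. Identify $T_xW$ with $\C^m$ and $E_x$ with $\C^r$ unitarily, using the given trivialization over $\partial_-W$. At boundary points require that $\xi=\C^{m-1}\times\{0\}$ and that $Z$ be a positive multiple of the last basis vector. Then $\nabla s(x)$ is within $Ck^{-1/2}$ of the complex linear map $\partial s(x)$. At the points considered below, $\partial s(x)$ has norm at most $C$ and the relevant value of $\mu$ is at least $\eta/2$. These inequalities define a compact set of complex linear maps, independent of $x$ and $k$. Consequently, an open property which holds on this compact set holds for $\nabla s(x)$ when $k$ is large, uniformly in $x$. Likewise, a function which is continuous near this set is uniformly bounded at $\nabla s(x)$.

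\subsection{Proof of Properties a.\ and b.}
Let $x\in V$, so that $\mu(\partial s(x))\geq\eta$. A complex linear surjection $A$ has symplectic kernel, and it restricts to a complex isomorphism on the symplectic orthogonal of this kernel. By the remark $\nabla s(x)$ is onto, its kernel $T_xV$ is symplectic, and b.\ holds.\\

\noindent If moreover $x\in\partial W$, then $\mu(\partial s(x)|_\xi)\geq\eta$. Hence $\nabla s(x)|_\xi$ is onto and $s|_{\partial W}$ is transverse to zero. The Liouville field $Z_V$ of $\lambda|_V$ is the $\omega$--orthogonal projection of $Z$ to $TV$. Consider a complex linear $A$ with $A|_\xi$ onto. There is $u\in\xi$ with $A(Z-u)=0$, so $\ker A$ is not orthogonal to $Z$. The $\omega$--orthogonal projection $Z_A$ of $Z$ to the complex subspace $\ker A$ is also the metric projection, and thus $g(Z_A,Z)=g(Z_A,Z_A)>0$. By the remark $g(Z_V,Z)>0$. As $Z$ is orthogonal to $\partial W$, the field $Z_V$ crosses the boundary in the same direction as $Z$. This proves a.\hfill$\Box$

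\subsection{Proof of Property c.}
The filling is a page of an open book in the manner of Giroux and Mohsen \cite{Gi}. Put $\delta=\eta/2$ and
$$N=\{x\in\partial_-W:s'(x)=0\},\qquad P=\{x\in N:f(x)\in[\delta,\infty)\subset\C\}.$$
For $t\in[0,\delta]$ let $L_t=\{x\in N:f(x)=t\}$. Note that $L_0=\partial_-V$.\\

\noindent{\it The manifold $N$}: Along $N$ we have $\mu(\partial s'|_\xi)\geq\eta$. By the remark, $N$ is a closed submanifold of $\partial_-W$ transverse to $\xi$, and $\xi_N=\xi\cap TN$ is symplectic. Thus $\alpha|_N$ is a contact form. Its Reeb field is $R_N=R+u_N$ with $u_N\in\xi$, and the ratio $|u_N|/|R|$ is a continuous function of the linear map $\nabla s'(x)$. Hence $R_N$ has length at most $C$ for the metric $g$, that is, at most $Ck^{1/2}$ for $g_k$. If $r=1$ then $N=\partial_-W$ and all this is clear.\\

\noindent{\it The levels $L_t$}: From now on $f$ is regarded as a function on $N$. It satisfies
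\begin{equation}\label{eq:df}
df=ikf\,\alpha+\nabla f.
\end{equation}
In particular $df=\nabla f$ on $\xi_N$. At a point of $L_t$ we have $|s|=t\leq\eta/2$, so $\mu(\partial s|_\xi)\geq\eta/2$. The remark yields three facts, each of them evident in the complex linear case:
\begin{itemize}
\item[-] The map $df:\xi_N\to\C$ is onto.
\item[-] Its kernel $K$ is symplectic.
\item[-] On the symplectic orthogonal $K'$ of $K$ in $\xi_N$, oriented by $d\alpha$, the isomorphism $df:K'\to\C$ preserves the orientation.
\end{itemize}
By the first two, $\{L_t\}$ is a smooth family of closed contact submanifolds with contact distributions $K$. Gray's theorem implies that $L_0$ and $L_\delta$ are contactomorphic.\\

\noindent{\it The page}: At a point of $P$, equation (\ref{eq:df}) and the bound on $R_N$ give
$$b:=\operatorname{Im}df(R_N)\geq k\delta-Ck^{1/2}>0$$
for large $k$. So $\operatorname{Im}f$ vanishes transversely along $P$. Since $f$ is a submersion along $L_\delta$, the set $P$ is a compact hypersurface of $N$ with boundary $L_\delta$. It is transverse to $R_N$, and therefore $d\alpha|_P$ is symplectic.\\

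\noindent It remains to see that the boundary is convex. At a point of $L_\delta$ take $u,v\in K'$ with $df(u)=1$ and $df(v)=i$. Then $d\alpha(u,v)>0$ and
$$TP=K\oplus\R u\oplus\R(R_N-bv).$$
The vector $Z_P=-u/(b\,d\alpha(u,v))$ satisfies $\iota_{Z_P}d\alpha=\alpha$ on $TP$. Indeed, both sides vanish on $K$ and on $u$, and both take the value $1$ on $R_N-bv$. So $Z_P$ is the Liouville field of $\alpha|_P$. As $df(Z_P)<0$, it points out of $P$. Hence $(P,\alpha|_P)$ is a Liouville filling of $L_\delta\cong\partial_-V$.\hfill$\Box$

\subsection{Proof of Theorem \ref{thm:sub}}
The complex bordism groups $\Omega^U_*$ vanish in odd degrees, by the theorem of Milnor and Novikov \cite{St}. Since $BU(r)$ has only even--dimensional cells, so do the groups $\Omega^U_*(BU(r))$. Thus $(Y,\xi)$ bounds a compact stably complex manifold $Q$ over which $E$ extends. After interior connected sums we may assume that $Q$ is connected. By Corollary \ref{cor:em}, $W=Q^\circ$ is a Liouville cobordism with convex end $(Y,\xi)$. The bundle $E$ is trivial near $\partial_-W$, because it extends over the removed ball. Theorem \ref{thm:zero} provides the section.\hfill$\Box$

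\section{Normal cobordisms and surgery.}\label{sec:surgery}

We do not control the diffeomorphism type of the zero set. The following weaker relation is sufficient.

\begin{definition}\label{def:normal}
Let $(M',\zeta')$ and $(M,\zeta)$ be closed almost contact manifolds of the same dimension, and let $\tau$ be the complex bundle $(\R\oplus TM,\zeta)$. A normal cobordism from $(M',\zeta')$ to $(M,\zeta)$ consists of a compact cobordism $\Gamma$ from $M'$ to $M$, a retraction $\rho:\Gamma\to M$ and an isomorphism of real bundles
$$T\Gamma\oplus\C^l\cong\rho^*\tau\oplus\C^l.$$
We require that the induced stable complex structure on $\Gamma$ restrict on the two ends to those of $\zeta'$ and $\zeta$, up to homotopy.
\end{definition}

\noindent The next statement is an instance of the method of \cite{BCS}. We give the proof in the form that we need.

\begin{proposition}\label{prop:surgery}
Let $\dim M=2n-1\geq5$. Suppose that there is a normal cobordism from a Liouville fillable contact manifold $(M',\xi')$ to $(M,\zeta)$. Then $\zeta$ is homotopic to a Liouville fillable contact structure.
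\end{proposition}

\begin{proof}
We construct a Liouville cobordism from the disjoint union of $(M',\xi')$ and some Stein fillable spheres to a contact structure on $M$ homotopic to $\zeta$. Stacking it on the fillings gives the result. The cobordism can be built separately over each component of $M$, so we assume that $M$ is connected. Note that $\rho|_{M'}$ has degree one, and so $M'\neq\emptyset$.\\

\noindent The stable tangent bundle of $\Gamma$ is pulled back by $\rho$ from the finite complex $M$. Surgery below the middle dimension \cite[Theorem 1.2]{Wa1} therefore modifies $\Gamma$, $\rho$ and the bundle isomorphism, away from $\partial\Gamma$, so that $\rho$ becomes $n$--connected. The result is again a normal cobordism. Since $\rho$ is a retraction, the inclusion $M\subset\Gamma$ is now an isomorphism on $\pi_j$ for $j\leq n-1$. Hence the pair $(\Gamma,M)$ is $(n-1)$--connected.\\

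\noindent By \cite[Theorem 3]{Wa2}, if a cobordism $\Gamma$ is $j$--connected relative to one end and $j\leq\dim\Gamma-4$, then it is built on that end with handles of index greater than $j$. This applies with $j=n-1$ because $n\geq3$. Dually, $\Gamma$ is built on $M'$ with handles of index at most $n$. Let $S$ be the new boundary sphere of $\Gamma^\circ$. Then $\Gamma^\circ$ is built on $M'\sqcup S$ with one additional $1$--handle.\\

\noindent Lemma \ref{lem:destab} gives an almost complex structure on $\Gamma^\circ$ which induces the class of $\xi'$ on $M'$ and $\zeta$ on $M$. The stabilization of its restriction to $S$ extends over the removed ball. By Theorem \ref{thm:bcs}, this restriction is homotopic to a Stein fillable contact structure $\xi_S$. Theorem \ref{thm:el} makes $\Gamma^\circ$ a Liouville cobordism with concave end $(M',\xi')\sqcup(S,\xi_S)$. The contact structure on its convex end $M$ is homotopic to $\zeta$.
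\end{proof}

\section{The construction of the filling.}\label{sec:end}

\subsection{The auxiliary surface}
Let $X$ be the blow--up of a complex $2$--dimensional torus at one point, and $J_X$ its complex structure. We only use that $X$ is closed, connected and almost complex, and that $\chi(X)=1$. By Hopf's theorem there is a vector field $v$ on $X$ with a single zero $x_0$, at which its linearization is the identity.\\

\noindent On $M\times X$, the zero set of a transverse section of the bundle $TX$ has its stable tangent bundle pulled back from $M$, and it projects to $M$ with degree $\chi(X)$. This is the reason for our choice of $X$.

\subsection{Proof of Theorem \ref{main}}
Let $\zeta$ be an almost contact structure on $M$ and $\tau=(\R\oplus TM,\zeta)$.\\

\noindent{\it The fillable manifold}: Since $\Omega^U_{2n-1}=0$, there is a compact connected stably complex manifold $Q_0$ with boundary $(M,\zeta)$. Put $Q=Q_0\times X$ and $Y=\partial Q=M\times X$. Let $E\to Q$ be the pull--back of $(TX,J_X)$, so that $\R\oplus TY=\tau\oplus E$. Theorem \ref{thm:bem} gives a contact structure $\xi_Y$ on $Y$ homotopic to $\zeta\oplus J_X$. By Corollary \ref{cor:em}, $W=Q^\circ$ is a Liouville cobordism with convex end $(Y,\xi_Y)$. The bundle $E$ is trivial near $\partial_-W$, since it extends over the removed ball.\\

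\noindent Apply Theorem \ref{thm:zero} with $m=n+2$ and $r=2$. We obtain a section $s$ of $E$ with zero set $V$, and a contact manifold $(M',\xi')=\partial_+V$ of dimension $2n-1$ with Liouville filling $P\cup V$. Let $\zeta'$ be the almost contact structure of $\xi'$.\\

\noindent{\it The normal cobordism}: Attach a collar $[0,1]\times Y$ to $W$ along $\{0\}\times Y$. Extend $s$ over it to a smooth section of $E$ which is transverse to zero and equals the pull--back of $v$ near $\{1\}\times Y$. Its zero set $\Gamma\subset[0,1]\times Y$ is a cobordism from $M'$ to $M\times\{x_0\}=M$. The projection $\rho:\Gamma\to M$ is a retraction. Over $\Gamma$ there is an exact sequence of real bundles
$$0\longrightarrow T\Gamma\longrightarrow\rho^*\tau\oplus E\stackrel{ds}{\longrightarrow}E\longrightarrow0.$$
Along $M'$ we have $T\Gamma=TV$. Choose a complement of $T\Gamma$ which is $(TV)^\omega$ along $M'$ and is the summand $E$ along $M$. It defines an isomorphism
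$$\Phi:T\Gamma\oplus E\longrightarrow\rho^*\tau\oplus E.$$
Over $M$ the map $\Phi$ is the identity, because so is the linearization of $v$. Over $M'$ the form $\Phi^*\omega$ is the direct sum of $\omega|_{TV}$ and a form on $E$ taming $J_X$, by Theorem \ref{thm:zero}.b. It therefore determines the class of $\zeta'\oplus J_X$. On the other hand, along $Y$ the form $\omega$ determines the class of $\xi_Y$, which is that of $\zeta\oplus J_X$. Hence $\Phi^*(\zeta\oplus J_X)$ is homotopic to $\zeta'\oplus J_X$ over $M'$.\\

\noindent Choose a complex bundle $E'$ with $E\oplus E'\cong\C^l$. Then $\Phi\oplus\mathrm{id}_{E'}$ is an isomorphism $T\Gamma\oplus\C^l\cong\rho^*\tau\oplus\C^l$ as in Definition \ref{def:normal}. Proposition \ref{prop:surgery} yields a contact structure $\xi$ on $M$, homotopic to $\zeta$, and a Liouville filling $U$ of $(M,\xi)$.\\

\noindent{\it Connectedness}: The domain $U$ is assembled from $V$, the punctured surgered cobordisms of Proposition \ref{prop:surgery}, the page $P$ and the Stein fillings of the spheres. Map $V$ to $Q_0$ by the projection $Q\to Q_0$, and map the surgered cobordisms to $M\subset Q_0$ by $\rho$. These maps agree on $M'$. They extend over $P$ and over the Stein fillings, because on the boundary of each of these pieces they factor through a ball. We obtain a continuous map $U\to Q_0$ which is the identity on $M$.\\

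\noindent Let $U_1$ be a component of $U$. Its boundary is non--empty by Stokes' theorem, and it is a union of components of $M$ which is null--homologous in $Q_0$. Since $Q_0$ is connected, the kernel of $H_{2n-1}(M)\to H_{2n-1}(Q_0)$ is generated by $[M]$. Hence $\partial U_1=M$, and $U$ is connected.\hfill$\Box$\\

\noindent Corollary \ref{cor:tight} follows, since Liouville fillable structures are tight \cite{Ni,BEM}.

\subsection{Other structures in the same class}
According to the preprints \cite{BGMZ,Zh}, in dimension at least $5$ a homotopy class which contains a tight structure also contains a tight structure without strong fillings. Corollary \ref{cor:tight} removes the hypothesis. Combined with those results and \cite{BEM}, Theorem \ref{main} shows that every class contains an overtwisted structure, a tight non--fillable one and a Liouville fillable one. Our argument does not decide whether every class contains infinitely many Liouville fillable structures, and it does not prescribe the diffeomorphism type of the filling.

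\end{document}
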